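\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\hr}{{\mathfrak h_{\mathbb R}}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\Si}{\Sigma}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\mht}{\operatorname{mht}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

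\title[The $SL(3,\Z)$ symmetry of elliptic Macdonald functions]
{The $SL(3,\Z)$ symmetry of elliptic Macdonald functions
for arbitrary root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Felder and Varchenko found that the simplest $q$-deformed $sl_2$ conformal
block on an elliptic curve satisfies two integral identities, which together
express a symmetry under $SL(3,\Z)$. Etingof and Varchenko extended the first
identity, the qKZB-heat equation, to higher rank in the trigonometric limit.
The second identity, the modular relation, is lost in that limit. In this
paper we prove the modular relation for every reduced irreducible root system
and all positive integer multiplicities, when the deformation parameter $\eta$
is small. The function which satisfies it is an elliptic deformation of the
Baker-Akhiezer function of Macdonald theory. We compute the scalar factor in
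the relation exactly.

We also prove an inversion formula for the associated integral transforms, and
show that they form a projectively flat $SL(3,\Z)$-connection. The proofs do
not use an integral representation.
\end{abstract}

\maketitle

\section{Introduction}

This paper grows out of questions raised in \cite{FV2,EV2}.

Felder, Tarasov and Varchenko \cite{FTV} constructed a $q$-analogue
$u(\la,\mu,\tau,\sigma,\eta)$ of the $sl_2$ conformal blocks on an elliptic
curve. It is a hypergeometric integral depending on two weights $\la,\mu$, two
elliptic moduli $\tau,\sigma$, and a deformation parameter $\eta$. For
one-dimensional integrals, Felder and Varchenko \cite{FV2} proved two quadratic
integral identities. The {\it qKZB-heat equation} links the moduli
$(\tau,\sigma)$, $(\tau,\tau+\sigma)$, $(\tau+\sigma,\sigma)$. The
{\it modular relation} links the moduli $(\tau,\sigma)$,
$(-1/\sigma,-\tau/\sigma)$, $(-1/\tau,\sigma/\tau)$. These identities show that
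$q$-deformation enlarges the modular group of conformal field theory to
$SL(3,\Z)$, the group which also governs the elliptic gamma function
\cite{FV1}. They were presented in \cite{FV2} as the beginning of an elliptic
Macdonald theory.

Etingof and Varchenko \cite{EV1,EV2} approached the higher rank case through
traces of intertwiners for $U_q(\mathfrak g)$. This corresponds to the
trigonometric limit $\tau,\sigma\to i\infty$. In \cite{EV2} they proved the
heat equation and an inversion formula for these traces. For
$\mathfrak g=sl_n$ and the module $S^{mn}\C^n$, the trace is essentially the
Baker-Akhiezer function of Macdonald theory \cite{ESt}. Chalykh \cite{Cha}
constructed this function for all root systems, and Chalykh and Etingof
\cite{CE} proved its heat equation, which is a form of Cherednik's
Macdonald-Mehta identity \cite{Ch}.

At the elliptic level, traces for quantum affine algebras were studied in
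\cite{EK,ESV,Su,RSV}, and explicit series of type $A$ in \cite{Shi,LNS}; for
recent work on non-stationary equations and Macdonald-Mehta identities for such
series, see \cite{DK,Sha}. All these objects are defined as power series in
$e^{2\pi i\tau}$ with a fixed value of $q$. The modular relation cannot be
tested on such series, since it involves three different values of $q$, and
both $\tau$ and $-1/\tau$. Its proof in \cite{FV2} rests on the explicit
integral, and no such integral is known for a general root system. We know of
no published relation of this kind in rank greater than one.

In this paper we prove the modular relation for all reduced irreducible root
systems $\Si$ and all positive integer multiplicities $m_\al$. We construct a
meromorphic function $F(\la,\mu;\tau,\sigma,\eta)$ which, up to normalization,
tends to Chalykh's function in the trigonometric limit and equals $u$ for
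$\Si=A_1$, $m=1$. If $\tau$, $\sigma$ and $\sigma/\tau$ lie in the upper
half-plane and $\eta$ is small, then
\begin{multline}\label{intro}
\int F(\la,\mu;\tau,\sigma,\eta)\,W(\mu)\,
F\Big(\frac\mu\sigma,\frac\nu\sigma;-\frac1\sigma,-\frac\tau\sigma,
\frac\eta\sigma\Big)\,
e^{-\frac{\pi i}{\eta\tau\sigma}(\sigma\la-\tau\mu+\nu)^2}\,d\mu\\
=e^{\pi i\kappa^2\eta^3/\tau\sigma}\,
F\Big(\frac\la\tau,\frac\nu\tau;-\frac1\tau,\frac\sigma\tau,
\frac\eta\tau\Big).
\end{multline}
Here $W$ is an explicit elliptic weight and
$\kappa=\frac14\sum_{\al>0}m_\al(m_\al+1)(\al,\al)\,\al$. We deduce that the
integral transforms with kernel $F$ are invertible and form a projectively flat
$SL(3,\Z)$-connection.

The heat equation is a tool here: we use it to define $F$, and the main result
is the modular relation. The idea of the proof is as follows. The function $F$
has three families of periods in $(\la,\mu)$ and satisfies resonance conditions
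on a family of hyperplanes. Among functions holomorphic at $\eta=0$, these
properties determine it up to a scalar. The integral in \eqref{intro} inherits
the periods and the resonance conditions. On a given cycle it converges only
for $\eta$ in a sector, but we show that the integrals over different cycles
glue to a function holomorphic at $\eta=0$. The scalar is then found by letting
the weights go to infinity.

Several ingredients come from earlier work. Resonance conditions are used to
characterize functions in \cite{ESt,Cha}, and to cancel residues in
\cite{FV2,EV2,CE}. Equations involving a Gaussian were proposed for elliptic
Macdonald-type series in \cite{LNS}. The indexing of kernels by pairs of
vectors in $\Z^3$ follows the treatment of the elliptic gamma function in
\cite{FHRZ}.

The paper is organized as follows. Section 2 contains the definitions and the
main results. In Section 3 we prove the affine Weyl group symmetry and the
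resonance conditions for the formal series, and in Section 4 its convergence
and uniqueness. In Section 5 we show that the integrals do not depend on the
cycle. Section 6 contains the proof of the heat equation, and Section 7 the
behavior of $F$ at infinity. The modular relation is proved in Section 8, and
the results on integral transforms in Section 9.

The results have two limitations. The function $F$ is constructed for $\eta$
in a strip around the real axis, but the integral identities are proved only
for $|\eta|$ below a bound depending on the moduli. Also, our functions are
scalar valued. We do not treat matrix valued traces for quantum affine
algebras, and outside the case $A_1$, $m=1$ we do not compare $F$ with affine
traces or with the series of \cite{Shi}.

\section{Elliptic Macdonald functions}

\subsection{Root systems and theta functions}
Let $\Si$ be a reduced irreducible root system in a Euclidean space $\hr$, with
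positive roots $\Si_+$, Weyl group $\W$, root lattice $Q$ and coroot lattice
$Q^\vee$. Extend the form bilinearly to the complexification $\h$, and write
$\la^2=(\la,\la)$. Assume that $\al^2=2$ for short roots, and put
$d_\al=\al^2/2$, $\al^\vee=\al/d_\al$.

Fix $\W$-invariant positive integers $m_\al$. The symbols $\sum_{\al,j}$ and
$\prod_{\al,j}$ run over $\al\in\Si_+$, $1\le j\le m_\al$. Define
$\rho,\kappa\in\hr$ and $k>0$ by
$$
\rho=\frac12\sum_{\al,j}\al,\qquad \kappa=\sum_{\al,j}jd_\al\al,\qquad
\sum_{\al,j}(\al,\la)^2=k\la^2 .
$$
Put $M=\sum_{\al>0}m_\al$ and $m^*=\max m_\al d_\al$. We write
$\e(t)=e^{2\pi it}$ and $q^t=\e(t\eta)$. In estimates, $C$ denotes a positive
constant which may change from line to line.

For $\IM\tau>0$ consider the odd theta function
$$
\vartheta(t;\tau)=\e(-t/2)\prod_{l\ge0}
\big(1-\e(t+l\tau)\big)\big(1-\e(-t+(l+1)\tau)\big),
$$
and set
$$
\Theta_\eta(\la;\tau)=\prod_{\al,j}\vartheta((\al,\la)+jd_\al\eta;\tau),\qquad
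D_\eta(\la;\tau)=\Theta_0(\la;\tau)\prod_{\al,j}
\frac{\vartheta(jd_\al\eta;\tau)}{jd_\al\eta\,\vartheta'(0;\tau)} .
$$
The function $\Theta_\eta$ is $Q^\vee$-periodic, and for $\gamma\in Q^\vee$
\begin{equation}\label{thetaper}
\Theta_\eta(\la+\tau\gamma;\tau)=
\e\big(-k(\gamma,\la)-k\gamma^2\tau/2-\eta(\kappa,\gamma)\big)\,
\Theta_\eta(\la;\tau).
\end{equation}

For a lattice $L\subset\C$ with Weierstrass function $\wp_L$, define the
{\it weight}
$$
W_L(u)=\prod_{\al,j}
\frac{1}{(jd_\al\eta)^2\big(\wp_L(jd_\al\eta)-\wp_L((\al,u))\big)},
\qquad u\in\h .
$$
It does not change if $u,\eta,L$ are multiplied by the same number. For
$L=\Z+\tau\Z$ it equals $D_\eta^2/(\Theta_\eta\Theta_{-\eta})$. If
$L=\om(\Z+\tau\Z)$, we put $\Theta^L_\eta(u)=\Theta_{\eta/\om}(u/\om;\tau)$.
Another choice of $\om,\tau$ multiplies $\Theta_\eta^L$ by the exponential of a
quadratic polynomial in $(u,\eta)$, which will never matter.

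We use the untwisted affine root system \cite{K}. Let
$\widehat\h=\hr\oplus\R\delta\oplus\R\Lambda_0$, where $\delta,\Lambda_0$ are
isotropic and orthogonal to $\hr$, and $(\delta,\Lambda_0)=1$. The real roots
are $\al+l\delta$, with $\al\in\Si$, $l\in\Z$; they carry the same numbers
$m,d$ as $\al$. Let $\widehat\Si_+$ be the set of positive real roots,
$\widehat Q_+$ the monoid it generates, and $\hgt$ the height. The affine Weyl
group is $\widehat\W=\W\ltimes Q^\vee$. The translations act by
\begin{equation}\label{transl}
\phi-K\Lambda_0+n\delta\ \mapsto\
(\phi+K\gamma)-K\Lambda_0+\big(n+(\phi,\gamma)+K\gamma^2/2\big)\delta,
\qquad \gamma\in Q^\vee .
\end{equation}
The vector $\widehat\rho=\rho+k\Lambda_0$ satisfies
$(\widehat\rho,\al^\vee)=m_\al$ for every simple affine root $\al$. (For the
additional simple root, evaluate the definition of $k$ on the coroot of the
highest root.)

\subsection{Definition of the functions}
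Let $X^\beta,Y^\beta,Z^\beta$ be formal exponentials, and put
$$
\Delta_\pm(X)=\prod_{\al\in\widehat\Si_+}\prod_{j=1}^{m_\al}
(1-q^{\pm jd_\al}X^\al).
$$
Consider the power series $P(X,Y)$ over $\Z[q^{\pm1}]$, with exponents in
$\widehat Q_+\times\widehat Q_+$, such that
\begin{equation}\label{bdry}
P(X,0)=\Delta_+(X),\qquad P(0,Y)=\Delta_+(Y).
\end{equation}
For such a series set
\begin{equation}\label{Hdef}
(\cH P)(X,Y)=\cG\left[\frac{P(X,Z)P(Z,Y)}{\Delta_+(Z)\Delta_-(Z)}\right],
\qquad \cG:\ Z^\zeta\mapsto q^{\zeta^2/2}X^\zeta Y^\zeta ,
\end{equation}
where $\cG$ is linear over series in $X,Y$.

\begin{lemma}\label{fixed}
The map $\cH$ has a unique fixed point $\cP$ satisfying \eqref{bdry}, and
$\cH^nP\to\cP$ for every $P$ satisfying \eqref{bdry}.
\end{lemma}

\begin{proof}
Clearly $\cH$ preserves \eqref{bdry}. The difference of two series satisfying
\eqref{bdry} contains only monomials $X^\beta Y^{\beta'}$ with
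$\beta,\beta'\ne0$. Since $\cG$ doubles the height of a monomial in $Z$, the
map $\cH$ strictly increases the order of such a difference with respect to the
total height.
\end{proof}

We substitute $X^{\phi+n\delta}=\e((\phi,\la))p^n$ and
$Y^{\phi+n\delta}=\e((\phi,\mu))s^n$, where $p=\e(\tau)$, $s=\e(\sigma)$. The
{\it elliptic Macdonald function} is
$$
f(\la,\mu;\tau,\sigma,\eta)=X^{-\rho}Y^{-\rho}\,\cP(X,Y).
$$

\begin{thm}\label{props}
There is a constant $A>0$ such that $f$ converges to a holomorphic function in
the region $\la,\mu\in\h$, $A|\IM\eta|<\min(\IM\tau,\IM\sigma)$. Locally
uniformly in $\tau,\sigma,\eta$, one has $|f|\le Ce^{C(|\la|^2+|\mu|^2)}$. The
function $f$ has the following properties.

(i) $f(\la,\mu;\tau,\sigma,\eta)=f(\mu,\la;\sigma,\tau,\eta)$, and
$f(w\la,w\mu)=f(\la,\mu)$ for $w\in\pm\W$.

(ii) $f$ is $Q^\vee$-periodic in $\la$ and in $\mu$, and for $\gamma\in Q^\vee$
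$$
f(\la+\tau\gamma,\mu+\sigma\gamma)=
\e\big(-k(\gamma,\la+\mu)-k\gamma^2(\tau+\sigma)/2\big)f(\la,\mu).
$$

(iii) For $\al\in\Si$, $l\in\Z$ and $1\le j\le m_\al$,
\begin{align*}
\e\big(j((\al,\mu)+l\sigma-lk\eta)\big)\,f(\la+\tfrac{j\eta}2\al,\mu)
&=f(\la-\tfrac{j\eta}2\al,\mu) &&\text{if }(\al,\la)+l\tau\in\Z,\\
\e\big(j((\al,\la)+l\tau-lk\eta)\big)\,f(\la,\mu+\tfrac{j\eta}2\al)
&=f(\la,\mu-\tfrac{j\eta}2\al) &&\text{if }(\al,\mu)+l\sigma\in\Z .
\end{align*}

(iv) $f(\la,\mu;\tau,\sigma,0)=\Theta_0(\la;\tau)\Theta_0(\mu;\sigma)$.

(v) Let $1,\tau,\sigma$ be linearly independent over $\Q$. If
$\tilde f(\la,\mu,\eta)$ is holomorphic on $\h\times\h\times\{|\eta|<\ep\}$ and
satisfies (ii) and (iii), then near $\eta=0$ we have $\tilde f=g(\eta)f$ with
$g$ holomorphic.
\end{thm}

The main results are stated for the {\it renormalized function}
$$
F(\la,\mu;\tau,\sigma,\eta)=
\frac{f(\la,\mu;\tau,\sigma,\eta)}{D_\eta(\la;\tau)D_\eta(\mu;\sigma)} .
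$$
The following examples are not used in the proofs.

{\bf Example 1.} At $p=s=0$, the function $f$ is a trigonometric polynomial
with exponents in the convex hull of $\W\rho$. Conditions (iii) with $l=0$ say
that $\e((\la,\mu)/\eta)f$ is a Baker-Akhiezer function in the sense of
\cite{Cha,CE}. In type $A$ it is the numerator of the trace function in
Example 3 of \cite{EV2}.

{\bf Example 2.} Let $\Si=A_1$, $m=1$, and identify $\la$ with the number
$(\al,\la)$. Let $u$ be the function of \cite{FV2} for one point of highest
weight $2$. The function
$\eta\,\e(-\la\mu/2\eta)\,u(\la,-\mu,\tau,\sigma,\eta/2)$ is holomorphic at
$\eta=0$, where two simple poles pinch the contour. Its integrand satisfies
(ii), and the resonance relations of \cite{FV2} give (iii). By (v), it differs
from $f$ by a factor independent of $\la,\mu$. Sun \cite{Su} identified this
$u$ with a trace for $U_q(\widehat{sl}_2)$.

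{\bf Example 3.} Solving $\cH\cP=\cP$ to first order in $\eta$ gives
$$
F=1+\pi i\eta\sum_{\al,j}jd_\al\sum_{l\in\Z}
\Big(1+\cot\pi((\al,\la)+l\tau)\,\cot\pi((\al,\mu)+l\sigma)\Big)+O(\eta^2).
$$

\subsection{Main results}\label{mainres}
A {\it regular cycle} for a lattice $L\subset\C$ is a real affine subspace
$\om'\xi+\om\hr$ of $\h$, where $\om,\om'$ is a basis of $L$, and $\xi\in\hr$
satisfies $(\al,\xi)\notin\Z$ for all $\al\in\Si$. We call $\om$ its
{\it direction}.

Each integrand below contains a Gaussian $\e(B(u-u_0)^2/2\eta)$ in the
integration variable $u$, with $B\in\C^\times$. The cycle, and its direction,
are {\it admissible} for $\eta$ if
$$
\pi/8\le\arg(B\om^2/\eta)\le7\pi/8 .
$$
The translation invariant complex measure $du$ is always normalized so that the
Gaussian has integral $1$. An identity {\it holds for small $\eta$} if for each
regular cycle there is $\eta_0>0$ such that the identity holds whenever
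$0<|\eta|<\eta_0$ and the cycle is admissible. The number $\eta_0$ may depend
on the moduli, but not on the variables in $\h$. Finitely many cycles suffice
to cover all arguments of $\eta$.

\begin{thm}\label{heat} (qKZB-heat equation)

Let $\IM\tau,\IM\sigma>0$ and $L=\Z+(\tau+\sigma)\Z$. For small $\eta$,
$$
\int F(\la,\nu;\tau,\tau+\sigma,\eta)\,W_L(\nu)\,
F(\nu,\mu;\tau+\sigma,\sigma,\eta)\,
\e\Big(-\frac{(\nu-\la-\mu)^2}{2\eta}\Big)d\nu=F(\la,\mu;\tau,\sigma,\eta).
$$
\end{thm}

We state the modular relation in homogeneous form. Fix $x\in\C^3$ with
$\RE x,\IM x$ linearly independent, and put $[a,b]=\det(x,a,b)$ for
$a,b\in\C^3$. Then
\begin{equation}\label{plucker}
[b,c][a,v]+[c,a][b,v]+[a,b][c,v]=0 ,
\end{equation}
and for real $a,b,c$
\begin{equation}\label{orient}
\IM\big(\,\overline{[a,b]}\,[a,c]\big)=\det(\RE x,\IM x,a)\det(a,b,c).
\end{equation}
Call $a\in\Z^3$ {\it positive} if $\det(\RE x,\IM x,a)>0$. For positive $a$,
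the group $L_a=[a,\Z^3]$ is a lattice in $\C$.

Two positive vectors $a,b$ form a {\it pair} if $\det(a,b,c)=1$ for some
$c\in\Z^3$. In this case set
\begin{equation}\label{Fab}
F_{ab}(u,u')=F\Big(\frac u{[a,b]},\frac{u'}{[a,b]};
\frac{[a,c]}{[a,b]},\frac{[b,c]}{[a,b]},\frac\eta{[a,b]}\Big).
\end{equation}
By \eqref{orient} both moduli lie in the upper half-plane. Another choice of
$c$ changes them by integers, so $F_{ab}$ does not depend on $c$. Finally, let
$$
\Gamma_{abc}(u,u',u'')=
\e\left(\frac{\big([b,c]u+[c,a]u'+[a,b]u''\big)^2}
{2\eta\,[a,b][b,c][c,a]}\right),\qquad
A_{abc}=\e\left(-\frac{\kappa^2\eta^3}{2[a,b][b,c][c,a]}\right).
$$

\begin{thm}\label{modular} (Modular relation)

Let $a,b,c$ be a basis of $\Z^3$, of either orientation, which consists of
positive vectors. For small $\eta$,
$$
\int F_{ab}(u,u')\,W_{L_b}(u')\,F_{bc}(u',u'')\,\Gamma_{abc}(u,u',u'')\,du'
=A_{abc}\,F_{ac}(u,u''),
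$$
where the integral is taken over a regular cycle for $L_b$.
\end{thm}

{\bf Remark 1.} Formula \eqref{intro} is the case of the standard basis and
$x=(\sigma,-\tau,1)$; there $W=W_{\Z+\sigma\Z}$.

{\bf Remark 2.} Let $\Si$ be the root system of a simply laced Lie algebra
$\mathfrak g$ with Coxeter number $h$. By the Freudenthal-de Vries formula,
$\kappa^2/2=m^2(m+1)^2\,h\dim\mathfrak g/24$. The number $h\dim\mathfrak g/24$
also occurs in the anomaly polynomial of the six-dimensional $(2,0)$ theory of
type $\mathfrak g$, see \cite{OSTY}. We make no use of this coincidence.

\subsection{Integral transforms}
A function $H(z,\eta)$, $z\in\C^n$, has {\it Gaussian growth} if for some
$\ep>0$ it is holomorphic on $\C^n\times\{|\eta|<\ep\}$ and bounded there by
$Ce^{C|z|^2}$. We identify two such functions if they agree near $\eta=0$.

Assume that $x$ is {\it generic}, meaning that
$\det(\RE x,\IM x,v)\ne0$ for all nonzero $v\in\Z^3$. Equivalently,
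$[v,\bar x]\ne0$ for all such $v$. For a positive primitive vector $a$, let
$\cE_a(x)$ be the space of functions $\varphi(u,\eta)$ such that
$\Theta_0^{L_a}\varphi$ has Gaussian growth and
\begin{equation}\label{Ea}
\e\Big(-j\,\frac{[\bar x,v]}{[a,\bar x]}\Big)\varphi(u+\tfrac{j\eta}2\al)
=(-1)^{m_\al}\varphi(u-\tfrac{j\eta}2\al)
\qquad\text{on the hyperplane }(\al,u)=[a,v],
\end{equation}
for all $v\in\Z^3$, $\al\in\Si$, $1\le j\le m_\al$. This space contains
$H\,\Theta^{L_a}_\eta\Theta^{L_a}_{-\eta}/\Theta^{L_a}_0$ for every $H$ of
Gaussian growth. For a pair $a,b$ and $\varphi\in\cE_b(x)$, put
$$
(K_{ab}\varphi)(u)=\int F_{ab}(u,u')\,W_{L_b}(u')\,\varphi(u')\,
\Gamma_{ab\bar x}(u,u',0)\,du' .
$$

\begin{thm}\label{transform}
The transform $K_{ab}$ is independent of the cycle and maps $\cE_b(x)$ to
$\cE_a(x)$. One has
$$
K_{ba}K_{ab}={\rm Id},\qquad K_{ab}K_{bc}=A_{abc}K_{ac},
$$
for every pair $a,b$ and every basis $a,b,c$ of positive vectors, respectively.
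\end{thm}

Let $\cE(x)=\cE_a(x)$, where $a$ is the positive one of the vectors
$\pm(1,0,0)$.

\begin{corollary}\label{flat}
For $g\in SL(3,\Z)$ and generic $x$ there are isomorphisms
$K_g(x):\cE(x)\to\cE(gx)$, which are compositions of transforms $K_{ab}$, such
that
$$
K_{g}(g'x)\,K_{g'}(x)=\e\big(\kappa^2\eta^3\,r_{g,g'}(x)/2\big)\,K_{gg'}(x).
$$
Here $r_{g,g'}(x)$ is a finite sum of terms $\pm1/([a,b][b,c][c,a])$, and does
not depend on the root system.
\end{corollary}

\section{The heat equation and the affine Weyl group}

\subsection{Statement of the result}
Put $\widehat f=X^{-\widehat\rho}Y^{-\widehat\rho}\cP$. For a real root $\al$,
let $S_\al$ multiply $X^\beta$ by $q^{(\al,\beta)/2}$. Two series are
{\it congruent modulo $X^\al-1$} if, for every monomial in $Y$, their
coefficients have the same finite sum along each string $\beta+\Z\al$ of
exponents of $X$.

\begin{proposition}\label{weyl}
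The series $\widehat f$ is invariant under the simultaneous action of
$\widehat\W$ on the exponents of $X$ and $Y$. For every real root $\al$ and
$1\le j\le m_\al$,
\begin{equation}\label{formalres}
Y^{j\al}S_\al^{j}\widehat f\equiv S_\al^{-j}\widehat f \pmod{X^\al-1}.
\end{equation}
\end{proposition}

\subsection{The rank one case}
In this section $x,y,z$ are scalar variables. Fix $m\ge1$. Consider Laurent
polynomials $h$ in $x^{1/2},y^{1/2}$ in which the exponents of each variable
are congruent modulo $\Z$. Call $h$ {\it resonant} if, for $1\le j\le m$,
$$
h(x^{-1},y^{-1})=h(x,y),\qquad y^jh(q^j,y)=h(q^{-j},y),\qquad
x^jh(x,q^j)=h(x,q^{-j}).
$$
The first lemma describes the known rank one Baker-Akhiezer function
\cite{ESt,Cha}.

\begin{lemma}\label{rankone}
There is a polynomial $P_1(x,y)$ over $\Z[q^{\pm1}]$ such that
$(xy)^{-m/2}P_1$ is resonant and $P_1(x,0)=P_1(0,x)=\prod_{j=1}^m(1-q^jx)$.
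\end{lemma}

\begin{proof}
Let $(q)_n=(1-q)\cdots(1-q^n)$, and put $P_1=\sum_{n=0}^mb_n(x)y^n$, where
$$
b_n(x)=(-1)^nq^{n(n+1)/2}\frac{(q)_m}{(q)_n(q)_{m-n}}
\prod_{l=n+1}^m(1-q^lx)\prod_{l=m-n+1}^m(1-q^{-l}x).
$$
By the $q$-binomial theorem, the coefficient of $x^ly^n$ is
$$
(-1)^{n+l}q^{(n+l)(n+l+1)/2}\sum_t
\frac{q^{t(t-n-l-m-1)}\,(q)_m}{(q)_t(q)_{n-t}(q)_{l-t}(q)_{m-n-l+t}} .
$$
So $P_1$ is symmetric. Comparing zeros and constant terms gives
$x^mb_{m-n}(1/x)=b_n(x)$, which is the first condition. The second condition
reads $q^{-jm}b_n(q^j)=b_{n+j}(q^{-j})$ for all $n\in\Z$. Both sides vanish
unless $n$ and $n+j$ lie between $0$ and $m$. In that range, for $j$ of either
sign,
$$
b_n(q^j)=q^{n(n+j-m)}
\frac{(q)_m(q)_{m+j}(q)_{m-j}}{(q)_n(q)_{m-n}(q)_{n+j}(q)_{m-n-j}} ,
$$
and the substitution $(n,j)\mapsto(n+j,-j)$ multiplies this by $q^{-jm}$. The
third condition follows by symmetry.
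\end{proof}

Let $\delta_m(z)=z^{-m}\prod_{j=1}^m(1-q^jz)(1-q^{-j}z)$, and let
$\cG_1:z^n\mapsto q^{n^2}(xy)^n$ for $n\in\frac12\Z$.

\begin{lemma}\label{rankoneconv}
If $h_1,h_2$ are resonant, then so is $h=\cG_1[h_1(x,z)h_2(z,y)/\delta_m(z)]$,
where the fraction is expanded at $z=0$.
\end{lemma}

\begin{proof}
We may assume that $\eta$ is a number with $\IM\eta>0$. Put $x=\e(u)$,
$y=\e(v)$, $z=\e(t)$. The series $h$ converges for all $u,v$, and equals the
normalized integral
$$
\int\frac{h_1(x,z)h_2(z,y)}{\delta_m(z)}\,
\e\Big(-\frac{(t-u-v)^2}{4\eta}\Big)dt
$$
over a horizontal line with $\IM t\gg0$. The poles are simple and lie at
$t=l\pm j\eta$, $l\in\Z$. The ratio of the values of the Gaussian at $l+j\eta$
and $l-j\eta$ is $(xy)^j$. Since $h_1,h_2$ are resonant, the product of
$h_1h_2$ with the Gaussian takes equal values at these two points. As
$\delta_m$ is even about $t=l$, the two residues cancel.

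So we may move the line to $\IM t\ll0$. Changing the signs of $t,u,v$ now gives
$h(x^{-1},y^{-1})=h(x,y)$. The exponents of $h$ are bounded below, hence also
above. Thus $h$ is a Laurent polynomial.

The ratio of the values of the Gaussian at $u=j\eta$ and $u=-j\eta$ is
$(z/y)^j$. Together with $z^jh_1(q^j,z)=h_1(q^{-j},z)$, this gives
$y^jh(q^j,y)=h(q^{-j},y)$. The third condition is proved in the same way.
\end{proof}

\subsection{Proof of Proposition \ref{weyl}}
Fix a simple affine root $\al$. We apply the previous subsection with
$m=m_\al$, with $q^{d_\al}$ in place of $q$, and with $x=X^\al$, $y=Y^\al$,
$z=Z^\al$. Write each exponent as $\beta=\beta_\perp+n\al$, where
$(\beta_\perp,\al)=0$ and $n\in\frac12\Z$. Call a series $P$ satisfying
\eqref{bdry} {\it $\al$-good} if in the expansion
$$
(xy)^{-m/2}P=\sum X^{\beta_\perp}Y^{\beta'_\perp}\,
h_{\beta_\perp,\beta'_\perp}(x,y)
$$
every component $h_{\beta_\perp,\beta'_\perp}$ is resonant. The exponents of a
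component are bounded below in terms of $\beta_\perp,\beta'_\perp$ alone. For a
resonant component they are therefore bounded above in the same way. So a limit
of $\al$-good series is $\al$-good.

Let $\Delta'_\pm$ be the product $\Delta_\pm$ with the root $\al$ omitted. The
reflection $s_\al$ permutes the remaining roots. Hence the components of
$\Delta'_+$ and of $1/(\Delta'_+\Delta'_-)$ are Laurent polynomials in one
variable, invariant under inversion of this variable. Multiplication by such a
polynomial preserves resonance. In particular,
$P_1(x,y)\Delta'_+(X)\Delta'_+(Y)$ is $\al$-good.

We have
$\cG(Z^{\zeta_\perp}z^n)=q^{\zeta_\perp^2/2}(XY)^{\zeta_\perp}\cG_1(z^n)$.
Each component of $\cH P$ involves only finitely many components of the factors
in \eqref{Hdef}, since $\widehat Q_+$ modulo $\al$ is a free monoid. By Lemma
\ref{rankoneconv}, $\cH$ preserves $\al$-good series. By Lemma \ref{fixed},
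$\cP$ is $\al$-good.

Since $\widehat\rho-m\al/2$ is orthogonal to $\al$, this means that
$\widehat f$ is $s_\al$-invariant and satisfies \eqref{formalres} for $\al$.
The simple reflections generate $\widehat\W$, and every real root is conjugate
to a simple one. The proposition is proved.

\section{Proof of Theorem \ref{props}}

\subsection{The support}
Write $\cP=\sum c(\beta,\beta')X^\beta Y^{\beta'}$ and
$w\cdot\beta=w(\beta-\widehat\rho)+\widehat\rho$. By Proposition \ref{weyl},
$c(w\cdot\beta,w\cdot\beta')=c(\beta,\beta')$.

\begin{lemma}\label{support}
If $c(\beta,\beta')\ne0$, then $\beta^2\le2(\widehat\rho,\beta)$, and likewise
for $\beta'$. Equivalently, the monomials $X^\phi Y^{\phi'}p^ns^{n'}$ of $f$,
where $\phi,\phi'\in Q-\rho$, satisfy
$$
\phi^2\le2kn+\rho^2,\qquad \phi'^2\le2kn'+\rho^2 .
$$
\end{lemma}

\begin{proof}
This is the usual argument for weights of integrable modules \cite{K}. The
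number $\widehat\rho^{\,2}-(\widehat\rho-\beta)^2
=(\widehat\rho,\beta)+(\widehat\rho-\beta,\beta)$ is constant on the orbit of
$\beta$, and this orbit lies in $\widehat Q_+$. If $\beta$ has minimal height
in the orbit, then $\widehat\rho-\beta$ is dominant, and both terms are
nonnegative.
\end{proof}

\subsection{Estimates of the coefficients}
For a Laurent polynomial $c$ in $q$, let $\|c\|$ be the sum of the absolute
values of its coefficients, and $\deg c$ the largest absolute value of its
exponents. Put $\cP=\Delta_+(X)\Delta_+(Y)\widetilde\cP$ and
$\Xi=\Delta_+/\Delta_-$. The equation $\cH\cP=\cP$ becomes
\begin{equation}\label{tildeP}
\widetilde\cP(X,Y)=\cG\big[\widetilde\cP(X,Z)\,\Xi(Z)\,\widetilde\cP(Z,Y)\big],
\qquad \widetilde\cP(X,0)=\widetilde\cP(0,Y)=1 .
\end{equation}

\begin{lemma}\label{norm}
The series $\sum\|c(\beta,\beta')\|\,u^{\hgt(\beta+\beta')}$ converges for
$0\le u<1$.
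\end{lemma}

\begin{proof}
Replace coefficients by their norms, $X^\beta$ by $u^{\hgt\beta}$, and
$Y^\beta$ by $v^{\hgt\beta}$. Then $\Xi$ and $\Delta_+$ are majorized by
$$
\Omega(u)=\prod_{\al\in\widehat\Si_+}
\Big(\frac{1+u^{\hgt\al}}{1-u^{\hgt\al}}\Big)^{m_\al},
$$
which converges for $u<1$. Let $\Omega_2(u,v)$ be the product of
$\Omega(u^nv^{n'})$ over coprime positive integers $n,n'$. It converges for
$u,v<1$ and satisfies
$\Omega_2(u,v)=\Omega_2(u,uv)\,\Omega(uv)\,\Omega_2(uv,v)$. So it majorizes all
iterates of the right hand side of \eqref{tildeP} starting from $1$. Hence it
majorizes $\widetilde\cP$.
\end{proof}

This lemma suffices for real $\eta$. For complex $\eta$ we must control the
factors $q^{\zeta^2/2}$.

\begin{lemma}\label{degree}
There is $A_0$ such that $\deg c(\beta,\beta')\le A_0\hgt(\beta+\beta')$.
\end{lemma}

\begin{proof}
Let $c(\beta,\beta')\ne0$ and $\chi=\beta+\beta'$. Let $\mht\chi\ge0$ be the
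minimum of $\hgt(w\cdot\beta+w\cdot\beta')$ over $w\in\widehat\W$; it depends
only on $\chi$. Write $\chi-2\widehat\rho=\phi-2k\Lambda_0+n\delta$, and apply
\eqref{transl} with $\gamma$ at bounded distance from $-\phi/2k$. This lowers
the height by $(\hgt\delta)\phi^2/4k+O(1+|\phi|)$. Since
$\chi^2=(\phi+2\rho)^2$, we get
\begin{equation}\label{gap}
\chi^2\le C(1+\hgt\chi-\mht\chi).
\end{equation}

We prove $\deg c(\beta,\beta')\le A_0\mht\chi$ by induction on $\mht\chi$. By
invariance we may assume that $\hgt\chi=\mht\chi$; then $\chi^2\le C$. Let
$b(\zeta)$ be the coefficients of $1/(\Delta_+\Delta_-)$, so that
$\deg b(\zeta)\le m^*\hgt\zeta$. We have
$$
c(\beta,\beta')=\sum_{\zeta=\zeta_1+\zeta_2+\zeta_3}
q^{\zeta^2/2}\,c(\beta-\zeta,\zeta_1)\,c(\zeta_2,\beta'-\zeta)\,b(\zeta_3).
$$
By \eqref{bdry}, the term with $\zeta=0$ has degree at most $m^*\hgt\chi$.
Consider a nonzero term with $\zeta\ne0$. Put $\chi_1=\beta-\zeta+\zeta_1$,
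$\chi_2=\beta'-\zeta+\zeta_2$, and
$$
g=\mht\chi-\mht\chi_1-\mht\chi_2
=\hgt(\zeta+\zeta_3)+\sum_{l=1,2}(\hgt\chi_l-\mht\chi_l).
$$
Then $g\ge\hgt\zeta\ge1$, so the induction hypothesis applies to
$\chi_1,\chi_2$. For $l=1,2$ we have $\chi_l^2\le Cg$ by \eqref{gap}, and
$\zeta_l^2\le C\hgt\zeta_l\le Cg$ by Lemma \ref{support}. The form is positive
semidefinite on the affine root lattice, and
$2\zeta=\chi-\chi_1-\chi_2+\zeta_1+\zeta_2$. Hence $\zeta^2\le Cg$. So the
degree of our term is at most $A_0(\mht\chi-g)+Cg$, where $C$ does not depend
on $A_0$. It remains to take $A_0\ge\max(C,m^*)$.
\end{proof}

\subsection{Convergence and properties (i)--(iv)}
By Lemmas \ref{norm} and \ref{degree}, for every $\ep>0$
$$
|c(\beta,\beta')|\le
C_\ep\exp\big((\ep+2\pi A_0|\IM\eta|)\hgt(\beta+\beta')\big).
$$
For $\beta=\phi+\rho+n\delta$ we have $\hgt\beta\le n\hgt\delta+C(1+|\phi|)$.
Take $A=A_0\hgt\delta$. On a compact set of parameters in the stated region,
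the terms of $f$ are then bounded by
$$
C\exp\big(-\ep'(n+n')+C|\phi|(1+|\la|)+C|\phi'|(1+|\mu|)\big)
$$
for some $\ep'>0$. Lemma \ref{support} gives absolute convergence and the
growth estimate.

By uniqueness in Lemma \ref{fixed}, $\cP$ is symmetric in $X,Y$. It is also
invariant under the diagram automorphism $-w_0$, where $w_0\in\W$ is the
longest element. Together with Proposition \ref{weyl} and \eqref{transl}, this
gives (i) and (ii).

Formula \eqref{formalres} for the root $\al+l\delta$ is the first line of
(iii); the factor $q^{-jlk}$ comes from the term $k\Lambda_0$ of
$\widehat\rho$. The second line follows by symmetry. At $q=1$ we have $\Xi=1$,
hence $\widetilde\cP=1$, which is (iv).

\subsection{Uniqueness}
Choose $\la_0,\mu_0$ with $\Theta_0(\la_0;\tau)\Theta_0(\mu_0;\sigma)\ne0$.
Subtracting a multiple $g(\eta)f$, we may assume that
$\tilde f(\la_0,\mu_0,\eta)=0$. Suppose that $\tilde f\ne0$. After dividing by
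a power of $\eta$, we have $\tilde f_0=\tilde f|_{\eta=0}\ne0$.

Let $(\al,\la)+l\tau\in\Z$, and expand
$\tilde f(\la+t\al/2,\mu,\eta)=\sum_n a_n(\eta)t^n$. With $m=m_\al$ and
$y=\e((\al,\mu)+l\sigma-lk\eta)$, condition (iii) gives
$$
\sum_{n=0}^{m-1}\big(y^jj^n-(-j)^n\big)\,a_n(\eta)\eta^n=O(\eta^m),
\qquad j=1,\dots,m .
$$
The matrix of this system is invertible for generic $y$, since at $y=0$ it is a
Vandermonde matrix. Hence $a_n(0)=0$ for $n<m$. So $\tilde f_0$ vanishes to
order at least $m_\al$ on each of these hyperplanes. The same holds in the
variable $\mu$.

Therefore $\tilde f_0/(\Theta_0(\la;\tau)\Theta_0(\mu;\sigma))$ is entire. It
is invariant under the shifts by $(\gamma,0)$, $(0,\gamma)$ and
$(\tau\gamma,\sigma\gamma)$, $\gamma\in Q^\vee$. A Fourier mode
$\e((\phi,\la)+(\phi',\mu))$ can occur in it only if
$(\phi,\gamma)\tau+(\phi',\gamma)\sigma\in\Z$ for all $\gamma$. This forces
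$\phi=\phi'=0$. So the quotient is a constant, and it vanishes at
$(\la_0,\mu_0)$. This contradiction proves (v) and Theorem \ref{props}.

\section{Independence of integrals of the choice of a cycle}

\subsection{Statement of the result}
Let $L\subset\C$ be a lattice, $B\in\C^\times$, and $z\mapsto u_0(z)$ a
surjective linear map $\C^n\to\h$. Let
$$
H(u,z,\eta)=\frac{H_0(u,z,\eta)}{\Theta^L_\eta(u)\Theta^L_{-\eta}(u)},\qquad
\Gamma(u)=\e\Big(\frac{B(u-u_0)^2}{2\eta}\Big),
$$
where $H_0$ has Gaussian growth in $(u,z)$. We say that
{\it the residues cancel} if the following holds for all $\al\in\Si$, $l\in L$,
$1\le j\le m_\al$, and generic $u$ with $(\al,u)=l$: the residues of the
function $t\mapsto(H\Gamma)(u+t\al/2)$ at $t=j\eta$ and $t=-j\eta$ add up to
zero.

\begin{thm}\label{indep}
If the residues cancel, there is a function $I(z,\eta)$ of Gaussian growth such
that $\int H\Gamma\,du=I(z,\eta)$ for small $\eta$, on every regular cycle. The
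Taylor series of $I$ at $\eta=0$ is
\begin{equation}\label{wick}
\exp\Big(-\frac{\eta}{4\pi iB}\nabla_u^2\Big)H\,\Big|_{u=u_0(z)},
\end{equation}
where $\nabla^2_u$ is the Laplacian, and $H$ is expanded in powers of $\eta$
with meromorphic coefficients.
\end{thm}

We call \eqref{wick} the {\it formal Gaussian integral} of $H$. The proof
occupies the next three subsections.

\subsection{Parallel cycles}\label{parallel}
This step follows Section 5 of \cite{EV2}. Say that $\xi\in\hr$ has
{\it margin} $\ep$ if all numbers $(\al,\xi)$ are at distance at least $\ep$
from $\Z$. Let $V$ be the covolume of $L$, and put
$$
R=\frac{\ep V}{2m^*|\eta|}.
$$
Let $\om,\om'$ be a basis of $L$ with $|\om|\le R$, and let
$u\in\om'\xi+\om\hr$, where $\xi$ has margin $\ep$. Then each $(\al,u)$ is at
distance at least $\ep V/|\om|\ge2m^*|\eta|$ from $L$. The usual lower bound
for a theta function away from its zeros gives
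\begin{equation}\label{Hbound}
|H|\le C|\eta|^{-2M}e^{C(|u|^2+|z|^2)},
\end{equation}
with $C$ independent of $\om,\om',\xi$. So for $|\eta|$ below a bound
independent of $\om$, the integral over every such admissible cycle converges.

We claim that the integral does not depend on $\xi$. In one alcove, the points
of margin $\ep$ form a convex set, and Cauchy's theorem applies. It remains to
compare $\xi$ with its mirror image $\xi'$ in a wall $(\al,\cdot)=n$ of its
alcove. The segment $[\xi,\xi']$ is parallel to $\al$. It crosses no other
wall, so it keeps margin $\ep$ for all roots other than $\pm\al$. Integrate
first along $\om\R\al$, with the other variables fixed. The poles between the
two lines of integration are the points $(\al,u)=l\pm jd_\al\eta$ with
$l\in n\om'+\Z\om$. Their residues cancel in pairs, which proves the claim.

Denote the integral by $I_\om(z,\eta)$. For fixed $\om$ it is entire in $z$,
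and holomorphic in small $\eta$ in a sector of opening $3\pi/4$.

\subsection{Change of direction}

\begin{lemma}\label{turn}
Let $\om,\tilde\om$ be primitive vectors of $L$ which make an angle less than
$\pi/8$. Then $I_\om=I_{\tilde\om}$ for all small $\eta$ for which both are
admissible.
\end{lemma}

\begin{proof}
Fix $z$, and choose $\ep$ and a point $\xi_0$ of margin $2\ep$. List, in
angular order, the primitive vectors of $L$ of length at most $R$ in the angle
between $\om$ and $\tilde\om$. There are $O(R^2)$ of them, and all directions
in this angle are admissible.

Let $\om_1,\om_2$ be neighbors in the list. As for Farey fractions, they form a
basis of $L$, because the triangle with vertices $0,\om_1,\om_2$ contains no
other lattice point. Also $|\om_1+\om_2|>R$, so we may assume that
$|\om_2|>R/2$. Choose a point
$$
u_*\in(\om_1+\om_2)\xi_0+L\otimes Q^\vee
$$
in a fixed bounded fundamental domain of $L\otimes Q^\vee$. By Section
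\ref{parallel}, we can compute $I_{\om_1}$ on $u_*+\om_1\hr$ and $I_{\om_2}$ on
$u_*+\om_2\hr$.

Connect the central parts of these two cycles by the chain
$$
u=u_*+\Big((1-t)\frac{\om_1}{|\om_1|}+t\frac{\om_2}{|\om_2|}\Big)y,
\qquad 0\le t\le1,\quad y\in\hr,\quad |y|\le c_0R .
$$
Modulo $Q^\vee$, the $\om_2$-coordinate of $u$ is $\xi_0+ty/|\om_2|$. It has
margin $\ep$ if $c_0$ is a small constant depending only on $\ep$ and $\Si$.
So the chain contains no poles, and \eqref{Hbound} holds on it.

By Stokes' theorem, $I_{\om_1}-I_{\om_2}$ is a sum of integrals over the parts
$|y|\ge c_0R$ of the two cycles and over the side $|y|=c_0R$ of the chain.
(The Gaussian alone has the same integral over both cycles, of order
$|\eta|^{\dim\h/2}$.) On these sets $|\Gamma|\le e^{-c_1|y|^2/|\eta|}$ for
small $\eta$, with a constant $c_1>0$. Since $R$ is proportional to $1/|\eta|$,
summing over the list gives
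$$
|I_\om-I_{\tilde\om}|\le Ce^{-c_2/|\eta|^3},\qquad c_2>0 .
$$

The left hand side is the absolute value of a holomorphic function of $\eta$ in
a sector of opening greater than $\pi/2$. In the variable $\eta^{-3}$, this
function decays exponentially in a sector wider than a half-plane. By the
Phragm\'en-Lindel\"of principle it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{indep}}
Choose finitely many primitive vectors of $L$, going around the origin, such
that neighbors make angles less than $\pi/8$. Any given direction can be
included among them. For a given $\eta$, the admissible directions form two
opposite arcs of length $3\pi/8$, and $I_{-\om}=I_\om$. By Lemma \ref{turn},
the functions $I_\om$ glue to a holomorphic function $I$ on
$\C^n\times\{0<|\eta|\le\eta_0\}$ for some $\eta_0>0$.

For $z$ in a nonempty open set, the cycles $u_0(z)+\om\hr$ are regular for all
chosen $\om$. Near these cycles $H$ is holomorphic at $\eta=0$ and bounded by
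$Ce^{C|u|^2}$. The Laplace method shows that $I(z,\eta)$ is bounded as
$\eta\to0$ and has the asymptotic expansion \eqref{wick}.

The Laurent coefficients of $I$ with respect to $\eta$ are entire in $z$. Those
of negative index vanish on an open set, hence everywhere. So $I$ is
holomorphic at $\eta=0$, and \eqref{wick} is its Taylor series. On the circle
$|\eta|=\eta_0$, estimate \eqref{Hbound} gives $|I|\le Ce^{C|z|^2}$. By the
maximum principle the same bound holds inside the circle. The theorem is
proved.

\section{Proof of Theorem \ref{heat}}

\subsection{Properties of the integrands}
At $q=1$, the series $X^{-\widehat\rho}\Delta_+(X)$ is multiplied by
$(-1)^{m_\al}$ under the reflection in a real root $\al$. This is clear for
simple roots and follows for the others by conjugation. Hence
$$
\Theta_0(\la-t\al/2;\tau)=(-1)^{m_\al}\e(-lkt)\,\Theta_0(\la+t\al/2;\tau)
\qquad\text{if }(\al,\la)+l\tau\in\Z .
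$$
By this formula and \eqref{thetaper}, properties (ii) and (iii) of $f$ are
equivalent to the following properties of $F_{ab}$. For $v\in\Z^3$ and
$\gamma\in Q^\vee$,
\begin{equation}\label{per}
F_{ab}(u+[a,v]\gamma,\,u'+[b,v]\gamma)=F_{ab}(u,u').
\end{equation}
For $v\in\Z^3$, $\al\in\Si$ and $1\le j\le m_\al$, with the notation
$t=(\al,u)-[a,v]$ and $t'=(\al,u')-[b,v]$,
\begin{align}
\e(jt'/[a,b])\,F_{ab}(u+\tfrac{j\eta}2\al,u')
&=(-1)^{m_\al}F_{ab}(u-\tfrac{j\eta}2\al,u')&&\text{if }t=0,\label{R1}\\
\e(jt/[a,b])\,F_{ab}(u,u'+\tfrac{j\eta}2\al)
&=(-1)^{m_\al}F_{ab}(u,u'-\tfrac{j\eta}2\al)&&\text{if }t'=0.\label{R2}
\end{align}
These are identities of meromorphic functions on the hyperplanes. Condition
\eqref{R1} makes sense for any function of $u$, any fixed $u'$, and any
$b\in\C^3$ with $[a,b]\ne0$.

\begin{lemma}\label{integrand}
Let $a,b$ be a pair, let $c\in\C^3$ satisfy $[a,c][b,c]\ne0$, and let
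$u''\in\h$. Suppose that $\varphi(u')$ satisfies \eqref{R1} with
$(b,c,u',u'')$ in place of $(a,b,u,u')$, and that $\Theta_0^{L_b}\varphi$ is
entire. Put
$$
J=F_{ab}(u,u')\,W_{L_b}(u')\,\varphi(u')\,\Gamma_{abc}(u,u',u'').
$$
Then the residues of $J$ with respect to $u'$ cancel, and $J$ satisfies
\eqref{R1} for $(a,c,u,u'')$. If $b,c$ is a pair and
$\varphi=F_{bc}(u',u'')$, then $J$ also satisfies \eqref{R2} for $(a,c,u,u'')$.
\end{lemma}

\begin{proof}
Put $t''=(\al,u'')-[c,v]$ and $U=[b,c]u+[c,a]u'+[a,b]u''$. By \eqref{plucker},
$$
(\al,U)=[b,c]t+[c,a]t'+[a,b]t'' .
$$
Shift one variable of $\Gamma_{abc}$ by $j\eta\al/2$ and by $-j\eta\al/2$. The
ratio of the two values is
\begin{align*}
&\e\big(jt'/[a,b]-jt''/[a,c]\big)&&\text{for the variable $u$, if }t=0,\\
&\e\big(jt/[a,b]+jt''/[b,c]\big)&&\text{for the variable $u'$, if }t'=0,\\
&\e\big(jt'/[b,c]-jt/[a,c]\big)&&\text{for the variable $u''$, if }t''=0 .
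\end{align*}
The first line and \eqref{R1} for $F_{ab}$ give \eqref{R1} for $J$. The third
line and \eqref{R2} for $F_{bc}$ give \eqref{R2} for $J$.

The second line, \eqref{R2} for $F_{ab}$, and the assumption on $\varphi$ show
that $F_{ab}\,\varphi\,\Gamma_{abc}$ takes equal values at $u'\pm j\eta\al/2$
if $t'=0$. The weight $W_{L_b}$ has simple poles at these two points, and it is
invariant under the reflection in the hyperplane $t'=0$. So the residues
cancel.
\end{proof}

Suppose that any two of the vectors $a,b,c$ form a pair. By Lemma
\ref{integrand} and the growth estimate of Theorem \ref{props}, Theorem
\ref{indep} applies to
$$
H=\Theta_0^{L_a}(u)\,\Theta_0^{L_c}(u'')\,
F_{ab}(u,u')\,W_{L_b}(u')\,F_{bc}(u',u''),
$$
with integration variable $u'$ and $z=(u,u'')$. Thus the integral
\begin{equation}\label{Iabc}
I_{abc}(u,u'')=\int F_{ab}\,W_{L_b}\,F_{bc}\,\Gamma_{abc}\,du'
\end{equation}
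does not depend on the cycle, and
$\Theta_0^{L_a}(u)\Theta_0^{L_c}(u'')I_{abc}$ has Gaussian growth.

\subsection{Proof of Theorem \ref{heat}}
Let $x=(\sigma,-\tau,1)$, $a=(1,0,0)$, $c=(0,1,0)$ and $b=a+c$. The theorem
says that $I_{abc}=F_{ac}$. Both sides are holomorphic at $\eta=0$. So it
suffices to take $\eta$ near the positive imaginary axis, and the cycle
$(\tau+\sigma)\xi+\hr$ with $\xi$ in the fundamental alcove.

Put $Z^{\phi+n\delta}=\e((\phi,\nu))(ps)^n$. On this cycle $|Z^\al|<1$ for all
$\al\in\widehat\Si_+$. After multiplication by
$X^\rho Y^\rho D_\eta(\la;\tau)D_\eta(\mu;\sigma)$, the integrand is the
Gaussian times the absolutely convergent series
$\cP(X,Z)\cP(Z,Y)/(\Delta_+(Z)\Delta_-(Z))$. The integral of $Z^\zeta$ against
the Gaussian is $q^{\zeta^2/2}X^\zeta Y^\zeta$. So termwise integration gives
$\cH\cP=\cP$. The theorem is proved.

\section{Behavior at infinity}

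\subsection{Statement of the result}
Consider the function
$$
G(\la,\mu;\tau,\sigma,\eta)=
\frac{f(\la,\mu;\tau,\sigma,\eta)}
{\Theta_{-\eta}(\la;\tau)\,\Theta_\eta(\mu;\sigma)}
=1+\sum_{\ell\ge1}\eta^\ell G_\ell(\la,\mu;\tau,\sigma).
$$
By \eqref{thetaper} and (ii), it has the periods $(\gamma,0)$, $(0,\gamma)$ and
$(\tau\gamma,\sigma\gamma)$, $\gamma\in Q^\vee$. Fix $\gamma_0\in Q^\vee$ with
$(\al,\gamma_0)>0$ for all $\al\in\Si_+$. Call a sequence of points $(\la,\mu)$
{\it escaping} if along it
$$
\frac{\IM\la}{\IM\tau}-\frac{\IM\mu}{\IM\sigma}=t\gamma_0+O(1),
\qquad t\to+\infty,
$$
and the distances from $(\al,\la)$ to $\Z+\tau\Z$ and from $(\al,\mu)$ to
$\Z+\sigma\Z$ are bounded below by a positive number.

\begin{proposition}\label{infinity}
For $\ell\ge1$, the function $G_\ell$ and all its derivatives in $\la,\mu$ tend
to zero along every escaping sequence.
\end{proposition}

We first show that $G$ has a formal limit $N(p,s)$, then that the limit exists
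analytically in each order in $\eta$, and finally that $N=1$.

\subsection{The formal limit}
Let $\Theta=\Theta_{-\eta}(\la;\tau)\Theta_\eta(\mu;\sigma)$. Let $T$ be the
operator which fixes $Y,s$ and acts by
$$
T(X^\phi p^n)=q^{-(\kappa,\gamma_0)}X^{\phi+k\gamma_0}\,
p^{\,n+(\phi,\gamma_0)+k\gamma_0^2/2}.
$$
By \eqref{thetaper}, $T\Theta=\Theta$. For $t\in\Z_{\ge0}$ put $f_t=T^tf$, so
that $f_t/\Theta=G(\la+t\tau\gamma_0,\mu)$.

The series $f_t$ and $\Theta$ satisfy (ii). Their monomials
$X^\phi Y^{\phi'}p^ns^{n'}$ satisfy
\begin{equation}\label{parab}
n,n'\ge0,\qquad \phi^2\le2kn+C,\qquad \phi'^2\le2kn'+C ,
\end{equation}
with $C$ independent of $t$. Indeed, by (ii) the set of pairs $(\phi,n)$
occurring in $f$, or in $\Theta$, is stable under the translations
\eqref{transl} with $K=k$. These translations preserve $\phi^2-2kn$ and can
make $\phi$ bounded.

\begin{lemma}\label{formallimit}
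There is $N\in\C[q^{\pm1/2}][[p,s]]$ such that $f_t-N\Theta$ has order at least
$t/2-C$ in $(p,s)$ for all $t$. Moreover, $N(p,0)=1$.
\end{lemma}

\begin{proof}
The coefficient of $X^{-\rho}Y^{-\rho}$ in $\Theta$ is a series in $p,s$ with
constant term $1$. So there is a series $N_t(p,s)$ such that this coefficient
vanishes in $E=f_t-N_t\Theta$. We claim that $E$ has order at least $t/2-C$.
We may assume that $E\ne0$.

For $\xi\in\hr$, give the monomial $X^\phi Y^{\phi'}p^ns^{n'}$ the $\xi$-degree
$$
n+(\phi,\xi)+\sqrt2\,\big(n'+(\phi',\xi)\big),
$$
and let $v_\xi$ denote the lowest $\xi$-degree of a series. By \eqref{parab},
the homogeneous components of our series are Laurent polynomials, and
$v_\xi(E)$ is a continuous piecewise linear function of $\xi$. The product
formula gives
\begin{equation}\label{vtheta}
v_\xi(\Theta)=(1+\sqrt2)\Big(-(\rho,\xi)+
\sum_{\al+l\delta\in\widehat\Si_+}m_\al\min\big(0,(\al,\xi)+l\big)\Big).
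\end{equation}
By (ii), the function $\psi(\xi)=v_\xi(E)-v_\xi(\Theta)$ is $Q^\vee$-periodic.
So we need only consider $\xi$ in a fixed ball. There $v_\xi(f_t)\ge-C$ and
$|v_\xi(\Theta)|\le C$.

Let $\xi$ lie on exactly one wall $(\al,\xi)+l=0$, where $\al\in\Si_+$. After
the shift $\la\mapsto\la+t\tau\gamma_0$, conditions (iii) become
\begin{align*}
f_t(\la+\tfrac{j\eta}2\al,\mu)&\equiv
q^{*}\big(Y^{-\al}s^{\,t(\al,\gamma_0)-l}\big)^j
f_t(\la-\tfrac{j\eta}2\al,\mu)&&\pmod{X^\al p^l-1},\\
f_t(\la,\mu-\tfrac{j\eta}2\al)&\equiv
q^{*}\big(X^{\al}p^{\,t(\al,\gamma_0)+l}\big)^j
f_t(\la,\mu+\tfrac{j\eta}2\al)&&\pmod{Y^\al s^l-1},
\end{align*}
where $q^*$ denotes a power of $q$. The monomials $X^\al p^l$ and $Y^\al s^l$
have $\xi$-degree $0$, while the monomials in parentheses have $\xi$-degree at
least $t$. Hence each homogeneous component of $f_t$ of degree less than $t-C$
is divisible by
\begin{equation}\label{binomials}
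\prod_{j=1}^{m_\al}(1-q^{-jd_\al}X^\al p^l)(1-q^{jd_\al}Y^\al s^l).
\end{equation}
Every homogeneous component of $\Theta$ is divisible by \eqref{binomials} too.
So there is $C_1$, independent of $t$, such that the lowest component of $E$ is
divisible by \eqref{binomials} whenever $\psi(\xi)<t-C_1$.

Assume this inequality, and cross the wall at $\xi$ with velocity $y\in\hr$.
The slope of $v_\xi(E)$ drops by the width of the Newton polytope of the lowest
component, measured by $(\phi,y)+\sqrt2(\phi',y)$. By divisibility, this width
is at least $(1+\sqrt2)m_\al|(\al,y)|$. By \eqref{vtheta}, the latter number is
exactly the drop for $v_\xi(\Theta)$. Inside an alcove, $v_\xi(E)$ is concave
and $v_\xi(\Theta)$ is affine. Thus, in any ball on which $\psi<t-C_1$, the
function $\psi$ is concave on generic segments. By continuity it is concave in
this ball.

Suppose that $\min\psi<t-C_1$. A concave function with an interior minimum is
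constant, so the set where the minimum is attained is open and closed. Hence
$\psi$ is constant. Then $v_\xi(E)$ has gradient $-(1+\sqrt2)\rho$ on the
fundamental alcove. So $E$ contains a monomial with
$(\phi+\rho)+\sqrt2(\phi'+\rho)=0$. Both $\phi+\rho$ and $\phi'+\rho$ lie in
$Q$, and therefore $\phi=\phi'=-\rho$. This contradicts the choice of $N_t$.
We conclude that $v_0(E)=\psi(0)\ge t-C_1$, which proves the claim.

Now $f_{t+1}=N_t\Theta+TE$. The coefficient of $X^{-\rho}Y^{-\rho}$ in $TE$ is
that of $X^{-\rho-k\gamma_0}Y^{-\rho}$ in $E$, multiplied by fixed powers of
$p$ and $q$. So $N_{t+1}-N_t$ has order at least $t/2-C$, and $N=\lim N_t$ has
the required property.

Finally, put $q_0=\prod_{\al,j}q^{-jd_\al/2}$. The coefficient of
$Y^{-\rho}s^0$ in $\Theta$ is $q_0\Theta_{-\eta}(\la;\tau)$. In $f$ it is
$$
X^{-\rho}\Delta_+(X)=q_0\,\Theta_{-\eta}(\la;\tau)
\prod_{\al,j}\prod_{l\ge0}
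\frac{1-q^{jd_\al}X^\al p^l}{1-q^{-jd_\al}X^\al p^l}.
$$
The operator $T^t$ replaces $X^\al$ in the last product by
$X^\al p^{t(\al,\gamma_0)}$, so this product tends to $1$. Hence $N(p,0)=1$.
\end{proof}

\subsection{Convergence to the limit}
Expand $f_t=\sum\eta^\ell f_{t,\ell}$ and $N=\sum\eta^\ell N_\ell$.

\begin{lemma}\label{poly}
On each compact subset of $\{\la,\mu\in\h,\ |p|,|s|<1\}$, the function
$f_{t,\ell}$ is bounded by a polynomial in $t$.
\end{lemma}

\begin{proof}
Call a series in $X^\beta,Y^{\beta'}$ and $\eta$ {\it moderate} if, for each
power of $\eta$, its coefficients grow at most polynomially in
$\hgt(\beta+\beta')$. Moderate series form a ring. The exponential of a
moderate series divisible by $\eta$ is moderate. Taking logarithms, we see that
$\Xi$ and $\Delta_+/(\Delta_+|_{\eta=0})$ are moderate. Let
$\epsilon(p)=\prod_{l\ge1}(1-p^l)^M$. By the Jacobi triple product identity,
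$\epsilon(p)\Delta_+(X)|_{\eta=0}$ is moderate.

We show by induction on $\ell$ that the coefficient $\widetilde\cP_\ell$ of
$\eta^\ell$ in $\widetilde\cP$ is moderate. We have $\widetilde\cP_0=1$. For
$\ell\ge1$, equation \eqref{tildeP} gives
\begin{equation}\label{euclid}
\widetilde\cP_\ell(X,Y)=\widetilde\cP_\ell(X,XY)+\widetilde\cP_\ell(XY,Y)
+S_\ell(X,Y),
\end{equation}
where $S_\ell$ is moderate by the induction hypothesis. The series
$\widetilde\cP_\ell$ contains only monomials with $\beta,\beta'\ne0$. So the
first term on the right contributes to $X^\beta Y^{\beta'}$ only if
$\hgt\beta>\hgt\beta'$, and the second only if $\hgt\beta<\hgt\beta'$.
Iterating as in the Euclidean algorithm, we write each coefficient of
$\widetilde\cP_\ell$ as a sum of at most $\hgt(\beta+\beta')$ coefficients of
$S_\ell$, of no larger height. Hence $\widetilde\cP_\ell$ is moderate.

Thus $\epsilon(p)\epsilon(s)\cP$ is moderate. A monomial
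$X^\phi Y^{\phi'}p^ns^{n'}$ of $\epsilon(p)\epsilon(s)f_t$ comes from a
monomial of this series of height $O(1+n+n'+t^2)$. Its coefficient is
multiplied by $q^{-t(\kappa,\gamma_0)}$, whose Taylor coefficients in $\eta$
are polynomials in $t$. Summation over the region \eqref{parab} gives the
lemma.
\end{proof}

By Lemma \ref{formallimit}, $f_{t+1,\ell}-f_{t,\ell}$ vanishes to order at
least $t/2-C$ at $p=s=0$. By Lemma \ref{poly} and the Schwarz lemma, it tends
to zero exponentially on compact sets. So $f_{t,\ell}$ converges locally
uniformly to the coefficient of $\eta^\ell$ in $N\Theta$. For generic real
$\la,\mu$, the function $\Theta|_{\eta=0}$ has no zeros with $|p|,|s|<1$.
Hence each $N_\ell$ is holomorphic in this bidisc, and
$$
G_\ell(\la+t\tau\gamma_0,\mu;\tau,\sigma)\to N_\ell(p,s)
$$
locally uniformly away from the zeros of $\Theta|_{\eta=0}$.

Modulo periods, an escaping sequence has the form $(\la+t\tau\gamma_0,\mu)$,
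with $t\in\Z$ and with $(\la,\mu)$ in a compact set which avoids these zeros.
So along an escaping sequence $G_\ell$ tends to $N_\ell(p,s)$. By Cauchy's
estimates its derivatives tend to zero.

\subsection{Proof of Proposition \ref{infinity}}\label{together}
It remains to show that $N=1$. For a pair $a,b$, define $G_{ab}$ from $G$ as in
\eqref{Fab}. For $z\in\C^3\otimes\h$, write $z_a=[a,z]\in\h$.

\begin{lemma}\label{escape}
Given finitely many pairs $a,b$, there is a sequence of points $z$ such that
the arguments of $G$ in all the functions $G_{ab}(z_a,z_b)$ form escaping
sequences.
\end{lemma}

\begin{proof}
Let $\tau,\sigma$ be the moduli of the pair $a,b$. The real linear function
$$
v\mapsto\frac{\IM([a,v]/[a,b])}{\IM\tau}-\frac{\IM([b,v]/[a,b])}{\IM\sigma}
$$
on $\C^3$ vanishes on the real hyperplane $\C x+\R^3$, and equals $1/\IM\sigma$
at $v=ia$. So it is a positive multiple of $\det(\RE x,\IM x,\IM v)$. Take
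$z=it\,a_0\otimes\gamma_0+O(1)$, where $a_0$ is a fixed positive vector. Each
unit ball meets a bounded number of the hyperplanes which we must avoid. Hence
the term $O(1)$ can be chosen so that $z$ stays at a fixed distance from all of
them.
\end{proof}

Let $a$, $b=a+c$, $c$ be as in the proof of Theorem \ref{heat}. Since
$W_L=D_\eta^2/(\Theta_\eta\Theta_{-\eta})$, that theorem says that $G_{ac}$ is
the formal Gaussian integral of $G_{ab}G_{bc}$ with respect to $\Gamma_{abc}$.
Put $u=z_a$, $u''=z_c$. By \eqref{plucker}, the center of the Gaussian is
$u'=z_b$. Each Taylor coefficient of \eqref{wick} involves finitely many
derivatives at this point. Passing to the limit along the sequence of Lemma
\ref{escape}, we obtain
\begin{equation}\label{NN}
N(p,s)=N(p,ps)\,N(ps,s).
\end{equation}

By (i), $G(\la,\mu;\tau,\sigma,\eta)=G(-\mu,-\la;\sigma,\tau,\eta)$, and this
substitution preserves escaping sequences. So $N(p,s)=N(s,p)$. By Lemma
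\ref{formallimit}, $N-1$ is therefore divisible by $ps$. If $N\ne1$, then
$N(p,ps)N(ps,s)-1$ has higher order in $(p,s)$ than $N-1$, contrary to
\eqref{NN}. The proposition is proved.

\section{Proof of Theorem \ref{modular}}

\subsection{The relation up to a scalar}
We must show that $I_{abc}=A_{abc}F_{ac}$, where $I_{abc}$ is the integral
\eqref{Iabc}. Both sides are holomorphic at $\eta=0$, so it suffices to compare
Taylor coefficients. By \eqref{wick}, these depend continuously on $x$ away
from their poles. So we may assume that the coordinates of $x$ are linearly
independent over $\Q$.

Let $v\in\Z^3$ and $\gamma\in Q^\vee$. By \eqref{plucker} and \eqref{per}, the
integrand of \eqref{Iabc} is invariant under the shift of $(u,u',u'')$ by
$([a,v]\gamma,[b,v]\gamma,[c,v]\gamma)$. This shift takes a regular cycle to a
regular cycle. Hence $I_{abc}$ satisfies \eqref{per} for the pair $a,c$. By
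Lemma \ref{integrand}, it satisfies \eqref{R1} and \eqref{R2} for this pair.

Thus $I_{abc}$, multiplied by the two denominators $D$ of $F_{ac}$, satisfies
the assumptions of Theorem \ref{props}(v). Therefore
\begin{equation}\label{uptoscalar}
I_{abc}=g(\eta)F_{ac}
\end{equation}
for some function $g$ holomorphic at $0$.

\subsection{Computation of the scalar}
For a lattice $L=\om(\Z+\tau\Z)$ with $\IM\tau>0$, put
$$
\Phi^{\om}_\eta(u;L)=
\frac{\Theta_{\eta/\om}(u/\om;\tau)}{D_{\eta/\om}(u/\om;\tau)} .
$$
Then $\Phi^{-\om}_\eta=\Phi^\om_\eta$, $W_L=1/(\Phi^\om_\eta\Phi^\om_{-\eta})$,
and
$$
F_{ab}(u,u')=\Phi^{[a,b]}_{-\eta}(u;L_a)\,G_{ab}(u,u')\,
\Phi^{[a,b]}_\eta(u';L_b).
$$
The function $\Phi$ is a product of Kronecker functions
$y\,\vartheta'(0)\vartheta(t+y)/(\vartheta(t)\vartheta(y))$. By Jacobi's
transformation formula, such a function is multiplied by $\e(ty/\tau)$ under
$(t,y,\tau)\mapsto(t/\tau,y/\tau,-1/\tau)$. So for a basis $\om,\om'$ of $L$,
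\begin{equation}\label{kron}
\Phi^{\om'}_\eta(u;L)=\e\Big(\pm\frac{\eta(\kappa,u)}{\om\om'}\Big)
\Phi^\om_\eta(u;L),
\end{equation}
where the sign is that of $\IM(\om'/\om)$.

Apply \eqref{kron} to the bases $([a,b],[a,c])$ of $L_a$, $([b,c],[b,a])$ of
$L_b$, and $([c,a],[c,b])$ of $L_c$. By \eqref{orient}, all three signs equal
$\ep=\det(a,b,c)$. With
$$
\Pi=[a,b][b,c][c,a],\qquad U=[b,c]u+[c,a]u'+[a,b]u'',
$$
we get
$$
F_{ab}\,W_{L_b}\,F_{bc}=
\Phi^{[a,c]}_{-\eta}(u;L_a)\,\Phi^{[a,c]}_\eta(u'';L_c)\;
G_{ab}\,G_{bc}\;\e\Big(-\frac{\ep\eta(\kappa,U)}{\Pi}\Big).
$$
So \eqref{uptoscalar} says that $g(\eta)G_{ac}$ is the formal Gaussian integral
of $G_{ab}G_{bc}\,\e(-\ep\eta(\kappa,U)/\Pi)$ with respect to
$\Gamma_{abc}=\e(U^2/2\eta\Pi)$.

The center of this Gaussian is the point $U=0$. Put $u=z_a$, $u''=z_c$, and
pass to the limit along the sequence of Lemma \ref{escape}, as in Section
\ref{together}. By Proposition \ref{infinity}, $g(\eta)$ is the Gaussian
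integral of $\e(-\ep\eta(\kappa,U)/\Pi)$. Since
$$
\frac{U^2}{2\eta\Pi}-\frac{\ep\eta(\kappa,U)}{\Pi}
=\frac{(U-\ep\eta^2\kappa)^2}{2\eta\Pi}-\frac{\kappa^2\eta^3}{2\Pi},
$$
we obtain $g(\eta)=A_{abc}$. Theorem \ref{modular} is proved.

\section{Integral transforms}

\subsection{Proof of Theorem \ref{transform}}
Condition \eqref{Ea} is condition \eqref{R1} for $(a,\bar x,u,0)$. Apply Lemma
\ref{integrand} with $c=\bar x$, $u''=0$, and then Theorem \ref{indep} with
$z=u$. We see that $K_{ab}$ does not depend on the cycle and maps $\cE_b(x)$ to
$\cE_a(x)$.

Formula \eqref{wick} extends $K_{ab}$ to an operator on formal series in $\eta$
with meromorphic coefficients. Its leading term is
$\varphi(u)\mapsto\varphi([b,\bar x]u/[a,\bar x])$, so this formal operator is
invertible. It suffices to prove the two identities for the formal operators.

By \eqref{plucker},
$$
\Gamma_{ab\bar x}(u,u',0)\,\Gamma_{bc\bar x}(u',u'',0)
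=\Gamma_{abc}(u,u',u'')\,\Gamma_{ac\bar x}(u,u'',0).
$$
The two sides write one nondegenerate quadratic function of $(u',u'')$ as a sum
of two squares in two ways. A formal Gaussian integral depends only on the
critical point and on the inverse of the quadratic form. So it may be computed
in either order. Apply this to
$$
F_{ab}(u,u')\,W_{L_b}(u')\,F_{bc}(u',u'')\,W_{L_c}(u'')\,\varphi(u'').
$$
Integrating first over $u''$ gives $K_{ab}K_{bc}\varphi$. Integrating first
over $u'$ gives $A_{abc}K_{ac}\varphi$, by Theorem \ref{modular}.

Given a pair $a,b$, complete it to a basis by a positive vector $c$. Since
$A_{bac}A_{abc}=1$, we have
$$
K_{ba}K_{ab}K_{bc}=A_{abc}K_{ba}K_{ac}=K_{bc}.
$$
As $K_{bc}$ is formally invertible, $K_{ba}K_{ab}={\rm Id}$. The theorem is
proved.

\subsection{Proof of Corollary \ref{flat}}
Consider the simplicial complex whose vertices are the primitive vectors of
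$\Z^3$ up to sign, and whose simplices are the subsets of bases. By a theorem
of Maazen \cite{M} (see also \cite{CP}), it is connected and simply connected.
For generic $x$, each vertex has exactly one positive representative.

By Theorem \ref{transform}, an edge path from $b$ to $a$ defines an isomorphism
$\cE_b(x)\to\cE_a(x)$. Two paths with the same ends differ by backtracking and
by moves across triangles. So their isomorphisms differ by a product of factors
$A_{a'b'c'}^{\pm1}$.

For $g\in SL(3,\Z)$, replacing $x,a,b$ by $gx,ga,gb$ changes neither
positivity, nor the spaces, nor the transforms. Let $e_1=(1,0,0)$. Then
$\cE(gx)$ is the space attached to $x$ and the vertex $\pm g^{-1}e_1$. Choose a
path from $\pm e_1$ to $\pm g^{-1}e_1$, and let $K_g(x)$ be the corresponding
isomorphism. The operators $K_g(g'x)K_{g'}(x)$ and $K_{gg'}(x)$ correspond to
two paths from $\pm e_1$ to $\pm(gg')^{-1}e_1$. This proves the corollary.

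\end{document}
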